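\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\ZZ{\mathcal{Z}}
\def\LL{\mathcal{L}}
\def\DD{\mathcal{D}}
\newcommand{\de}{\partial}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title[Non-uniqueness of forward tangent flows]{Non-uniqueness of forward tangent flows for the harmonic map heat flow into a real-analytic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using a degree argument based on the zero number, we construct a solution of the harmonic map heat flow from $\R^3$ into a closed real-analytic manifold which starts from a $0$-homogeneous map, is smooth except at the vertex of the initial datum, and has a continuum of different self-similar blow-up limits at that point. Thus the analyticity of the target does not imply the uniqueness of forward tangent flows.
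\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that a harmonic map heat flow coming out of a conical singularity can have more than one blow-up limit, even when the target and the link of the cone are real-analytic and the flow is smooth for all positive times. The models for the resolution of such a singularity are the self-similar expanders. They were studied in the equivariant case by Germain-Rupflin, Biernat-Bizo\'n and Germain-Ghoul-Miura (see \cite{GeRu,BiBi,GeGhMi}), and without symmetries by Deruelle-Lamm and Li (see \cite{DeLa,Li}). Following a proposal of Ilmanen \cite{Il}, Deruelle \cite{De} introduced a monotone relative entropy and proved that suitable solutions converge to expanders along sequences of rescalings. For non-positively curved targets he also proved that the solution is unique and self-similar. Related results for the mean curvature flow and the Ricci flow can be found in \cite{ChDaSc,DeOzSc}.

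The monotonicity formula does not tell whether the limit depends on the sequence of rescalings. For minimizing harmonic maps the analogous question is answered by Simon's theorem \cite{Si}: if the target is real-analytic, a tangent map with an isolated singularity is unique. White \cite{Wh} showed that this fails for smooth targets, and Topping \cite{To} found a similar phenomenon for the heat flow from surfaces. In these examples the oscillation is built into a non-analytic metric, and it is natural to ask whether analyticity restores uniqueness for flows coming out of cones. We prove that it does not. Our metric is polynomial, and the oscillation comes from the infinitely many unstable directions of the equator map. Notice that this is a different issue from the non-uniqueness of the Cauchy problem (cp. \cite{Co,Il,GeRu}), since here a single solution has many limits.

\subsection{Statement of the main Theorem}

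Let $u$ be a solution of the harmonic map heat flow on $\R^3\times(0,\infty)$ with $0$-homogeneous initial datum, and set
$$u_\lambda(x,t):=u(\lambda x,\lambda^2t).$$
We say that $u$ is an \emph{expander} if $u_\lambda=u$ for every $\lambda>0$. A \emph{forward tangent flow} of $u$ is a limit of $u_{\lambda_k}$ along a sequence $\lambda_k\to0$. We consider
$$N:=\Sp^4\times\Sp^3\times\Sp^3,\qquad u_0(x):=\big((\omega,0,0),(\omega,0),(\omega,0)\big),\qquad\text{where }\omega:=\frac{x}{|x|}.$$

\begin{theo}[Non-uniqueness of the forward tangent flow]\label{t:main}
There are real-analytic metrics on $N$, arbitrarily close in $C^\infty$ to the product of the round metrics, for which the harmonic map heat flow has a solution
$$u\in C^\infty\big((\R^3\times[0,\infty))\setminus\{(0,0)\};N\big),\qquad u(\cdot,0)=u_0,$$
with the following properties.
\begin{itemize}
\item[(i)] $|\nabla u|\le C/|x|$ and $|u-u_0|\le Ce^{-|x|^2/4t}$.
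\item[(ii)] Every sequence $\lambda_k\to0$ has a subsequence along which $u_{\lambda_k}$ converges smoothly on compact subsets of $\{x\ne0,\ t>0\}$. Every limit is an expander with initial datum $u_0$.
\item[(iii)] There is $\theta_0>0$ such that, for every $\theta\in[-\theta_0,\theta_0]$, the map $u$ has a forward tangent flow whose $\Sp^4$-component is continuous for $t>0$ and equals $(0,\cos\theta,\sin\theta)\in\R^3\times\R^2$ at $x=0$.
\end{itemize}
In particular, $u$ has a continuum of distinct forward tangent flows.
\end{theo}

By (i), the convergence in (ii) is also strong in $H^1_{loc}(\R^3)$ at each positive time. Three is the lowest dimension in which a non-constant $0$-homogeneous map has locally finite energy, and adding dummy variables gives examples in all higher dimensions. Although $u$ is smooth, the tangent flows that we find for $\theta=\pm\theta_0$ are singular along $\{x=0\}$, which puts them outside the scope of Simon's method. The theorem concerns only forward blow-ups: it says nothing about the tangent flows before a singular time, or about tangent maps of harmonic maps.

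\subsection{Sketch of the proof of Theorem \ref{t:main}}

The map $(\omega,0,0)$ into $\Sp^4$ is resolved by a circle of expanders, and $\theta$ is the position on this circle. The two $\Sp^3$-components are described by their latitudes $w_1$ and $w_2$. We perturb the product metric so that $w_1$ pushes $\theta$ towards $-\theta_0$ and $w_2$ pushes it towards $\theta_0$, each force vanishing when the corresponding latitude does. We then make the two forces dominate in turn, infinitely many times as $t\to0$.

\noindent$\bullet$ To make one of the latitudes small on a long interval of $\log t$, we prescribe for it a dense finite set of double zeros. This is done by a degree argument, in the spirit of the one used by Brunovsk\'y-Fiedler \cite{BrFi} to prescribe the dropping times of the zero number.

\noindent$\bullet$ The prescribed double zeros use up all the sign changes of the initial datum. This prevents blow-up, because a singularity would cost one more sign change. The comparison with concentrated steady states behind this fact is known for the supercritical heat equation (cp. \cite{FiMaPo}). Our system has no such steady states, and we construct exact substitutes for them.

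\noindent$\bullet$ The other latitude must not become small. This follows from a gradient inequality for the expander entropy, which holds near the equator map among functions with a bounded number of sign changes.

\subsection{Plan of the paper}

In Section \ref{s:pre} we define the metric and collect the a priori estimates. In Section \ref{s:zeros} we construct smooth flows with prescribed double zeros. Section \ref{s:lower} contains the gradient inequality and the resulting lower bounds, and Section \ref{s:proof} the proof of Theorem \ref{t:main}.

\section{Preliminary results and computations}\label{s:pre}

Throughout the paper $r:=|x|$, $\rho:=r/\sqrt t$ and $\tau:=\log t$.

\subsection{The metric and the equivariant system}

We denote by $(y_0,v)\in\R^3\times\R^2$ the points of $\Sp^4$ and by $(y_i,z_i)\in\R^3\times\R$, $i=1,2$, those of the two copies of $\Sp^3$. For $\theta_0\in(0,\pi/8)$ we set
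$$\nu_1:=(\sin\theta_0,\cos\theta_0),\quad \nu_2:=(\sin\theta_0,-\cos\theta_0),\quad \alpha_i:=v\cdot\nu_i,\quad \eta:=v\cdot(1,0).$$
Thus $\{\alpha_1,\alpha_2\ge0\}$ is the sector $\{|\arg v|\le\theta_0\}$. If $g_0$ is the product metric, we define
$$g_\kappa:=g_0+\kappa\sum_{i=1}^2|y_0|^{16}\,\alpha_i^2\,z_i^{32}\,\big(|y_i|^2|dy_i|^2-(y_i\cdot dy_i)^2\big).$$
We will fix first $\theta_0$, and then let $\kappa>0$ be any sufficiently small number. No constant $C$ or $c$ below depends on $\kappa$.

For smooth data with bounded derivatives, the flow has a unique maximal smooth solution whose gradient is bounded on compact time intervals. It depends continuously on the data, and it continues as long as its gradient stays bounded. The group $O(3)$ acts isometrically through $y_0,y_1,y_2$, so the flow preserves the equivariant maps
$$u=(U,V_1,V_2),\qquad U=(\xi\,\omega,v),\qquad V_i=(\cos w_i\,\omega,\sin w_i),$$
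where $Y:=(\xi,v)\in\Sp^2$ and $w_i$ are radial. With $G(w):=\cos^4w\,\sin^{32}w$, the energy density is
$$\frac12|\nabla Y|^2+\frac12\sum_i|\nabla w_i|^2+\frac1{r^2}\Big(\xi^2+\sum_i\cos^2w_i+\kappa\,\xi^{16}\sum_i\alpha_i^2G(w_i)\Big).$$
The flow is therefore the system
\begin{gather}
\de_tw_i-\Delta w_i=r^{-2}\big(\sin2w_i-h_i\,G'(w_i)\big),\label{e:w}\\
\de_t\xi-\Delta\xi=q\,\xi-2r^{-2}\xi-16\kappa\, r^{-2}\xi^{15}\sum_i\alpha_i^2G(w_i),\label{e:xi}\\
\de_tv-\Delta v=q\,v-\sum_im_i\alpha_i\nu_i,\label{e:v}
\end{gather}
where
$$h_i:=\kappa\,\xi^{16}\alpha_i^2,\qquad m_i:=2\kappa\, r^{-2}\xi^{16}G(w_i),\qquad q:=|\nabla U|^2+9\sum_im_i\alpha_i^2 .$$
Norms are always taken in the ambient Euclidean spaces. We have $|\nabla U|^2\ge2\xi^2/r^2$ and $|\nabla V_i|^2\ge2\cos^2w_i/r^2$. Hence each $V\in\{U,V_1,V_2\}$ satisfies, with an absolute constant $C_0$,
\begin{equation}\label{e:quad}
|\de_tV-\Delta V|\le C_0|\nabla V|^2 .
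\end{equation}

\begin{lemma}[Small oscillation]\label{l:osc}
There are $\eps_0,C>0$ such that, if $V$ is smooth and satisfies \eqref{e:quad} and $|V-p|\le\eps_0$ in $B_{2R}\times[t-4R^2,t]$ for some point $p$, then $|\nabla V|\le C/R$ in $B_R\times[t-R^2,t]$.
\end{lemma}

\begin{proof}
Otherwise the usual point selection and a rescaling give a solution of \eqref{e:quad} in $B_1\times[-1,0]$ with $|V-p|\le\eps_0$, $|\nabla V|\le2$ and $|\nabla V(0,0)|=1$. Its gradient is uniformly H\"older continuous near $(0,0)$, which is impossible for small $\eps_0$.
\end{proof}

\subsection{Two barriers}

Let $\Phi$ be the solution of $\Phi''+\frac32\Phi'+\frac12\sin2\Phi=0$ which decreases from $\Phi(-\infty)=\pi/2$. Since the origin is a focus, $\Phi$ reaches zero. We translate it so that this first happens at $s=0$, and we set $\Phi(s):=0$ for $s>0$. Then $\frac\pi2-\Phi(s)\ge c\,e^{s/2}$ for $s\le0$. For functions of $s=\log r$ we have $\Delta=r^{-2}(\de_s^2+\de_s)$, and so
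\begin{equation}\label{e:Phi}
\Phi\big(\log(r/\eps)\big)\ \text{ and }\ \Phi(\log\rho)\ \text{ are subsolutions of }\ \de_tw-\Delta w=\frac{\sin2w}{2r^2}.
\end{equation}
For the second function we used that $t\ge r^2$ on its support. When we compare with these barriers, both functions will be close, near the origin, to a point where the nonlinearity is decreasing. The zero-order coefficient is then bounded from above, and the comparison principle applies.

Next we solve $\Psi''+\frac12\Psi'+\sin2\Psi=\delta_0$ backwards from $\Psi(0)=M<\pi/2$, $\Psi'(0)=0$. If $\delta_0=0$, the quantity $\frac12\Psi'^2+\sin^2\Psi$ increases backwards, and while $\Psi$ crosses $[-M,M]$ it gains at least
$$\frac12\int_{-M}^M\sqrt{2(\sin^2M-\sin^2s)}\,ds .$$
For $M$ close to $\pi/2$ it therefore exceeds $1$, and $\Psi$ reaches $-\pi/2$ monotonically at some $s=-S$, with $\Psi'(-S)>0$. The same is true for small $\delta_0\in(0,\sin2M)$. We fix such $M$ and $\delta_0$, with $\frac\pi2-M\le\eps_0$, and extend $\Psi$ by constants outside $[-S,0]$. From now on we assume that
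\begin{equation}\label{e:kappa}
\kappa\le\tfrac18\qquad\text{and}\qquad\kappa|G'(w)|\le\min\big\{\delta_0,\tfrac12|\sin2w|\big\}.
\end{equation}

\begin{lemma}[Squeezing]\label{l:squeeze}
Let $w=\pm w_i$, where $u$ is an equivariant solution with $|w_i|\le\pi/2$, and let $0<R<r_0$. If $w\ge M$ on $[R,r_0]\times\{t_1\}$ and on $\{r_0\}\times[t_1,t_1+R^2]$, then $w(\cdot,t_1+R^2)\ge M$ on $(0,r_0]$.
\end{lemma}

\begin{proof}
Since $G'$ is odd, $w$ solves \eqref{e:w}. Let $\underline w:=\Psi(\log(r/\eps(t)))$, where $\eps(t)^2:=R^2-(t-t_1)$. Where $\underline w$ is not constant we have $r\le\eps(t)$, so
$$\de_t\underline w=\frac{\Psi'}{2\eps^2}\le\frac{\Psi'}{2r^2}=\Delta\underline w+\frac{\sin2\underline w-\delta_0}{r^2}.$$
The constant $M$ is a subsolution of \eqref{e:w}, the constant $-\pi/2$ is a solution, and the corner of $\underline w$ is convex. Thus $\underline w$ is a subsolution, equal to $-\pi/2$ near the origin. We conclude by comparison, letting $t\uparrow t_1+R^2$.
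\end{proof}

\subsection{A priori estimates}

Let $\chi(\rho):=Ae^{-\rho^2}$. Given $t_*>0$ and polynomials $P_1,P_2$ with $P_i(0)=1$, we consider the smooth data
\begin{equation}\label{e:data}
U=\frac{(\rho\,\omega,\chi,0)}{\sqrt{\rho^2+\chi^2}},\qquad w_i=\arctan\frac{\chi\,\tanh P_i(\rho^2)}{\rho}\qquad\text{at }t=t_* .
\end{equation}
We fix $\theta_0$ so that $2-2\cos\theta_0<\eps_0^2$, and then $A$ so that $\eta\ge\cos\theta_0$ in \eqref{e:data} for $\rho\le1$. In the sequel a \emph{solution} is the maximal solution with data of the form \eqref{e:data}.

\begin{lemma}[A priori estimates]\label{l:apriori}
Every solution satisfies the following, with constants independent of $t_*$, $P_1$ and $P_2$.
\begin{itemize}
\item[(i)] $\xi\ge0$, $\alpha_i\ge0$, $|w_i|\le\pi/2$ and $w_i(0,t)=\pi/2$.
\item[(ii)] $|\nabla U|\le C/\sqrt t$, and in particular $\xi\le C\rho$.
\item[(iii)] $|v|+|w_i|\le Ce^{-\rho^2/4}$. Moreover, for $k\ge1$ and $t\ge2t_*$,
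$$|\de_\rho^kY|+|\de_\rho^kw_i|\le C_k\,\rho^{-k}e^{-\rho^2/5}.$$
The same holds for $t\ge(1+s)t_*$, with constants depending on $s>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The functions $\xi/r$ and $\cos w_i/r$ are radial solutions of linear heat equations in $\R^5$ with bounded potentials, so they remain non-negative. By \eqref{e:v},
\begin{equation}\label{e:alpha}
\de_t\alpha_1-\Delta\alpha_1=(q-m_1)\alpha_1+\cos(2\theta_0)\,m_2\alpha_2,
\end{equation}
and symmetrically for $\alpha_2$. This system is cooperative, so $\alpha_i\ge0$.

(ii) Since $\alpha_i\le2\eta\sin\theta_0$, \eqref{e:v} and \eqref{e:kappa} give $\de_t\eta-\Delta\eta\ge\xi^2\eta/r^2$. The function $y:=\eta/\cos\theta_0$ satisfies $y\ge|v|$, and hence $\de_ty-\Delta y\ge y(1-y^2)/r^2$. Using \eqref{e:Phi} and the inequality $\sin\pi y\le\pi y(1-y^2)$ on $[0,1]$, we get $y\ge\frac2\pi\Phi(\log\rho)$. Thus $|U-(0,1,0)|^2=2-2\eta\le\eps_0^2$ for small $\rho$. Now (ii) holds for $t\le(1+c)t_*$ by \eqref{e:quad} and Duhamel's formula, and at later times for $\rho\le c$ by Lemma \ref{l:osc}.

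If (ii) failed in the remaining region, we could rescale $Y$ at points where $\sqrt t\,|\nabla U|$ is large and almost equal to its supremum over the past. The terms containing $r^{-1}$ or $r^{-2}$ disappear in the limit. We would obtain a harmonic map flow $Y:\R\times(-\infty,0]\to\Sp^2$ with bounded gradient and $Y_x(0,0)\ne0$. The function $\zeta:=\xi+\eta\in[\cos\theta_0,2]$ solves $\zeta_t-\zeta_{xx}=|Y_x|^2\zeta$. Therefore the integral of $|Y_x|^2$ over $\R\times(-\infty,0)$ against the backward heat kernel is finite. On the other hand, in one dimension $|Y_x|^2$ is subcaloric by Bochner's formula, so each time slice contributes at least $|Y_x(0,0)|^2$. This is a contradiction.

(iii) By \eqref{e:w}, \eqref{e:xi} and $|\nabla Y|\ge|\nabla\arccos\xi|$, the functions $|w_i|$ and $\arccos\xi$ satisfy $\de_tf-\Delta f\le Cf/r^2$ where they are positive. Since $(\de_t-\Delta)e^{-\rho^2/4}=\frac3{2t}e^{-\rho^2/4}$, the first bound follows by comparison on $\{\rho\ge C\}$. The others follow from (ii) and interior estimates at the scale $\min\{r,\sqrt t\}$.
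\end{proof}

In particular, a sequence of solutions has a subsequence that converges smoothly, locally in $\{r>0\}$ and after the initial times. The limits solve \eqref{e:w}--\eqref{e:v} for $r>0$. Smooth solutions of an analytic parabolic system are analytic in the space variable (see \cite{Fr}), so solutions and their limits are analytic in $r>0$.

\subsection{The zero number}

We denote by $\ZZ(w)$ the number of sign changes of $w$ on $(0,\infty)$. A zero is \emph{multiple} if $\de_rw$ also vanishes there. Let $\phi$ be a bounded radial solution of $\de_t\phi=\Delta\phi+c\,\phi$, with $c$ bounded, in a ball, an annulus or the exterior of a ball. Assume that $\phi$ does not vanish on the lateral boundary. We use two classical facts.
\begin{itemize}
\item[(Z1)] Every alternating sequence of signs taken by $\phi(\cdot,t)$ is also taken by $\phi$ at each earlier time (see \cite{Ma}).
\item[(Z2)] In an annulus, the number of zeros of $\phi(\cdot,t)$ is finite after the initial time, and it drops strictly whenever there is a multiple zero (see \cite{An}).
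\end{itemize}
By (Z2), multiple zeros in an annulus occur at a discrete set of times, and by parity the drop is at least $2$. For a solution, $w_i$ is positive near the origin and satisfies such a linear equation elsewhere. We apply (Z2) in a small rectangle around a multiple zero and (Z1) on its two sides, and we obtain that
\begin{equation}\label{e:drop}
\ZZ(w_i(\cdot,t))\text{ is non-increasing, and drops by at least $2$ at each multiple zero.}
\end{equation}

\section{Flows with prescribed multiple zeros}\label{s:zeros}

In this section we first prove that a solution cannot concentrate unless multiple zeros approach the origin. We then use this fact as the compactness hypothesis of a degree argument.

\subsection{Concentrated comparison solutions}

Let $w_*$ be the solution of $\Delta w+r^{-2}\sin2w=0$ with $w_*(0)=\pi/2$ and $w_*'(0)=-1$ (cp. \cite{JaKa}). In the variable $\log r$ it is the separatrix of the pendulum $\ddot w+\dot w+\sin2w=0$, whose exponents at the origin have real part $-1/2$. Hence
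\begin{equation}\label{e:wstar}
|w_*|+r|w_*'|\le C(1+r)^{-1/2}\qquad\text{and}\qquad c\min\{r,1\}\le\tfrac\pi2-w_*\le Cr .
\end{equation}
We regard \eqref{e:w} as a scalar equation with a given coefficient $h$. The function $\varphi:=(\frac\pi2-w)/r$ then solves, in $\R^5$,
\begin{equation}\label{e:varphi}
\de_t\varphi-\Delta\varphi=F(r,\varphi)+h\,r^{-3}G'(\tfrac\pi2-r\varphi),\qquad F(r,\varphi):=\frac{2r\varphi-\sin2r\varphi}{r^3}.
\end{equation}
Notice that $|\de_\varphi F|\le4\varphi^2$ and $|\de^2_\varphi F|\le8|\varphi|$.

\begin{lemma}[Concentrated solutions]\label{l:comp}
Let $I$ be an interval of length at most $1$, and let $h$ be a smooth radial function with $|h|\le Hr^{16}$ in $B_1\times I$. For every $\eps<\eps(H)$ there is a solution $\tilde w$ of \eqref{e:w} in $B_1\times I$, with coefficient $h$, such that $(\frac\pi2-\tilde w)/r$ solves \eqref{e:varphi} across the origin and
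$$|\tilde w-w_*(\cdot/\eps)|\le\eps^6r,\qquad\big|\de_r\big(\tilde w-w_*(\cdot/\eps)\big)\big|\le C\eps^5 .$$
\end{lemma}

\begin{proof}
We rescale lengths by $\eps^{-1}$ and times by $\eps^{-2}$. We then work in $Q:=B_{1/\eps}\times\eps^{-2}I\subset\R^5\times\R$, where $|h|\le H\eps^{16}r^{16}$. We look for $\varphi=\varphi_*+\psi$, where $\varphi_*:=(\frac\pi2-w_*)/r$. The operator $L:=\Delta+\de_\varphi F(r,\varphi_*)$ has a bounded potential and is self-adjoint on $L^2(\R^5)$. Let $\Pi_-$ and $\Pi_+$ be its spectral projections on $(-\infty,0]$ and $(0,\infty)$. For $f$ bounded and supported in $Q$ we set
$$Tf(t):=\int_{-\infty}^te^{(t-s)L}\Pi_-f(s)\,ds-\int_t^\infty e^{(t-s)L}\Pi_+f(s)\,ds .$$
Then $(\de_t-L)Tf=f$ and $\|Tf(t)\|_2\le\int\|f(s)\|_2\,ds\le C\eps^{-9/2}\|f\|_\infty$. By the interior estimates on unit cylinders,
$$\|Tf\|_\infty+\|\nabla Tf\|_\infty\le C\eps^{-9/2}\|f\|_\infty .$$
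Equation \eqref{e:varphi} reads $(\de_t-L)\psi=\mathcal R(\psi)+\mathcal G(\psi)$, where $\mathcal R$ is the quadratic remainder of $F$ and $\mathcal G$ is the term containing $h$. Consider the radial functions with $\|\psi\|_\infty\le\eps^7$. On this set $|\mathcal R|\le C\eps^{14}$, and $\mathcal R$ has Lipschitz constant $C\eps^7$. Moreover $w=w_*-r\psi$ satisfies $|w|\le C(1+r)^{-1/2}$ in $Q$, so that
$$|G'(w)|+|G''(w)|\le C(1+r)^{-15}.$$
Therefore $\mathcal G$ and its Lipschitz constant are bounded by $CH\eps^{16}$. For small $\eps$, the map $\psi\mapsto T\big(\mathbf 1_Q(\mathcal R(\psi)+\mathcal G(\psi))\big)$ is a contraction of this set into itself, and its fixed point satisfies $|\nabla\psi|\le\eps^7$. Scaling back, we get the claim.
\end{proof}

\subsection{No concentration without multiple zeros}

\begin{prop}[Gradient bound]\label{p:noblow}
Let $u^k$ be solutions whose initial times are at most $\bar t$, and let $J\Subset(\bar t,\infty)$ be an open interval on which they are all defined. Fix $i$ and suppose that $u^k$ converges smoothly on compact subsets of $\{r>0\}\times J$. Let $w$ be the limit of $w^k:=w_i^k$, and assume that, for some $Z$ and $r_0>0$,
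\begin{itemize}
\item[(a)] $\ZZ(w^k(\cdot,t))\le Z$ and $w(\cdot,t)\not\equiv0$ for every $t\in J$;
\item[(b)] $w^k$ has no multiple zeros in $(0,r_0)\times J$.
\end{itemize}
Then $\nabla V_i^k$ is bounded, uniformly in $k$, on compact subintervals of $J$.
\end{prop}

\begin{proof}
We say that a time is \emph{good} if the conclusion holds in a neighborhood of it. By Lemma \ref{l:apriori}, $|\nabla V^k_i|\le C/r$ and $h_i^k\le Hr^{16}$ on $J$.

\emph{Step 1. The good times are dense.} For each $t$, the function $w(\cdot,t)$ has at most $Z$ sign changes, and so it has a weak sign near the origin. By Baire's theorem, every subinterval of $J$ contains an interval $J'$ such that $\sigma w\ge0$ on $(0,a)\times J'$, for some $a>0$ and $\sigma\in\{\pm1\}$. By (a), analyticity and the strong maximum principle, the inequality is strict. By \eqref{e:kappa}, $\sigma w$ is a bounded supercaloric function, for which the origin is removable. Shrinking $a$ and $J'$, we get $\sigma w\ge\delta>0$ on $(0,a)\times J'$.

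We claim that $\sigma w\to\pi/2$ as $r\to0$, locally uniformly in $J'$. Indeed, the limits of the parabolic rescalings of $\sigma w$ at points $(r_j,t_j)$, with $r_j\to0$ and $t_j$ in a compact subset of $J'$, solve
$$\de_tW-\Delta W=r^{-2}\sin2W\quad\text{in }(0,\infty)\times\R,\qquad\delta\le W\le\pi/2 .$$
The class of all such $W$ is compact, and it is invariant under scalings and time translations. Hence the infimum $m$ of their values is attained. At a minimum point $\sin2m\le0$, so $m=\pi/2$, and the claim follows.

Shrinking $a$ and $J'$ again, we have $\sigma w>M$ on $(0,a]\times\overline{J'}$. Fix a small $R$. For large $k$, Lemma \ref{l:squeeze} gives $\sigma w^k\ge M$ on $(0,a]\times J''$, where $J''$ is a fixed subinterval of $J'$. Thus $\sigma=1$, and the interior points of $J''$ are good by Lemma \ref{l:osc}.

\emph{Step 2. The slope at the origin is bounded.} Fix $t_0\in J$, and choose $r_1<\min\{r_0,1\}$ with $w(r_1,t_0)\ne0$. By Step 1 and (Z2), there are good times $t_1<t_0<t_2$, with $t_2-t_1<1$, such that $w(r_1,\cdot)\ne0$ on $[t_1,t_2]$ and the zeros of $w(\cdot,t_1)$ and $w(\cdot,t_2)$ in $(0,r_1]$ are simple. By (b), for large $k$ the number of zeros of $w^k(\cdot,t)$ in $(0,r_1)$ is constant on $[t_1,t_2]$. Hence $w(\cdot,t_1)$ and $w(\cdot,t_2)$ have the same number $p$ of zeros in $(0,r_1)$.

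Let $\tilde w^k$ be given by Lemma \ref{l:comp} with $h=h_i^k$, on an interval slightly larger than $[t_1,t_2]$. Set $\phi^k:=(w^k-\tilde w^k)/r$. At the times $t_1$ and $t_2$ we have $\frac\pi2-w^k\le C_1r$, while by \eqref{e:wstar}
$$\tfrac\pi2-\tilde w^k\ge c\min\{r/\eps,1\}-\eps^6r .$$
So at these times $w^k>0$ and $\phi^k>0$ on $[0,a]$, provided that $a$ and $\eps$ are small. On $[a,r_1]$, the function $\tilde w^k$ tends to zero in $C^1$ as $\eps\to0$, uniformly in $k$ and $t$. We can therefore fix $\eps$ so that, for all large $k$, the function $\phi^k$ does not vanish on $\{r_1\}\times[t_1,t_2]$ and has exactly $p$ sign changes in $(0,r_1)$ at the times $t_1$ and $t_2$.

By \eqref{e:varphi}, $\phi^k$ solves a linear equation with bounded potential in a ball of $\R^5$. By (Z1), at each $t\in(t_1,t_2)$ it takes an alternating sequence of $p+1$ signs starting with $+$. If $\phi^k(0,t)<0$, it would take an alternating sequence of $p+2$ signs at time $t$, and hence at time $t_1$, which is false. We conclude that
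\begin{equation}\label{e:slope}
|\de_rw^k(0,t)|\le2/\eps\qquad\text{for }t\in[t_1,t_2].
\end{equation}

\emph{Step 3. The time $t_0$ is good.} Suppose that, along a subsequence, the maximum $\lambda_k^{-1}$ of $|\nabla V_i^k|$ on $\R^3\times[t_1,t_2]$ diverges. It is attained at points $(x_k,s_k)$ with $|x_k|\le C\lambda_k$ and $s_k$ bounded away from $t_1$. We rescale by $\lambda_k$ about $(0,s_k)$. By \eqref{e:quad}, a subsequence converges in $C^1_{loc}$ to a non-constant ancient harmonic map flow $(\cos W\,\omega,\sin W)$ into the round $\Sp^3$, with bounded gradient. The function $\cos W/r\ge0$ solves a linear equation with bounded potential in $\R^5$, and it vanishes at $(0,0)$ by \eqref{e:slope}. By the strong maximum principle it vanishes identically, which is a contradiction.
\end{proof}

\subsection{Compactness}

We say that a solution is \emph{admissible of order $K$} if
\begin{itemize}
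\item it is defined for all $t\ge t_*$;
\item $P_1$ and $P_2$ have degree at most $2K$, and all their roots are real and positive;
\item $w_1$ and $w_2$ have no multiple zeros in $\{r<\sqrt{t_*}\}$.
\end{itemize}

\begin{lemma}[Compactness of admissible solutions]\label{l:cpt}
Let $t_*$ and $K$ be fixed, and let $u^k$ be admissible of order $K$. Up to a subsequence, the polynomials $P_i^k$ converge, and the solution associated with their limits is defined for all $t\ge t_*$.
\end{lemma}

\begin{proof}
By scaling we can take $t_*=1$. Suppose that $P^k:=P_i^k$ is unbounded. Since $P^k(0)=1$ and the roots are positive, along a subsequence the smallest root tends to $0$ and $P^k/|P^k|\to P^\infty\ne0$. Choose $r_0<1/2$ so small that $P^\infty(r^2)$ has a strict sign $\sigma$ on $(0,2r_0]$ and $\arctan(\chi/r)>M$ there. Then there is $M'>M$ such that, for each $R>0$ and all large $k$, we have $\sigma w_i^k(\cdot,1)\ge M'$ on $[R,2r_0]$. Near $r_0$, the function $w_i^k$ is bounded and solves a heat equation with a bounded source. Thus $\sigma w^k_i(r_0,t)\ge M$ for $t\in[1,1+R^2]$, if $R$ is small and $k$ is large. By Lemma \ref{l:squeeze}, $w^k_i(\cdot,1+R^2)$ has no zeros in $(0,r_0]$. But $w_i^k(\cdot,1)$ has a zero there, and this zero cannot disappear, since it stays simple and cannot reach $0$ or $r_0$. This contradiction shows that the polynomials are bounded.

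Let $u$ be the solution associated with the limit polynomials. Up to a subsequence, $u^k$ converges in $\{r>0,\ t>1\}$ to an extension of $u$. We now use the backward uniqueness theorem of \cite{EsSeSv}: a bounded smooth solution of $|\de_tw-\Delta w|\le C|w|$ in the exterior of a ball, which vanishes at some time, vanishes at all earlier times. Together with analyticity, it gives $w_i(\cdot,t)\not\equiv0$ for every $t>1$. By Proposition \ref{p:noblow} and Lemma \ref{l:apriori}(ii), the gradient of $u$ is bounded on bounded time intervals, and so $u$ is global.
\end{proof}

\subsection{The degree argument}

\begin{prop}[Prescribed multiple zeros]\label{p:degree}
Let $t_*>0$. For $i=1,2$, let $\Sigma_i\subset[\sqrt{t_*},\infty)\times(t_*,\infty)$ be a set of $K_i$ points with distinct radii and distinct times. Then there is an admissible solution of order $\max\{K_1,K_2\}$ such that the multiple zeros of $w_i$ are exactly the points of $\Sigma_i$, and
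$$\ZZ(w_i(\cdot,t))\le2\,\#\{(r',t')\in\Sigma_i:\ t'\ge t\}\qquad\text{for every }t\ge t_* .$$
\end{prop}

\begin{proof}
The pairs $P=(P_1,P_2)$ with $\deg P_i\le2K_i$ and $P_i(0)=1$ form an affine space of dimension $D:=2K_1+2K_2$. For $\lambda\in[0,1]$, let $\Sigma_i^\lambda$ be obtained from $\Sigma_i$ by replacing each time $t'$ with $t_*+\lambda(t'-t_*)$. Let $\Omega$ be the set of pairs $(P,\lambda)$ for which the solution exists up to and including the last of these times. It is relatively open. We define the continuous map $\mathcal F:\Omega\to\R^D$ whose components are the values of $w_i$ and $\de_rw_i$ at the points of $\Sigma_i^\lambda$.

For $\lambda=0$, \eqref{e:data} shows that $\mathcal F$ vanishes exactly when $P_i$ has a double root at $r'^2/t_*$ for each $(r',t')\in\Sigma_i$. By Hermite interpolation there is exactly one such $P$, and it is a non-degenerate zero. Thus $\mathcal F(\cdot,0)$ has degree $\pm1$.

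Now let $\mathcal F(P,\lambda)=0$ with $\lambda>0$. Initially $\ZZ(w_i)\le2K_i$, and by \eqref{e:drop} it drops by at least $2$ at each of the $K_i$ prescribed times. So there is equality throughout. In particular $P_i$ has $2K_i$ simple positive roots, $w_i$ has no other multiple zeros, and the stated bound on $\ZZ(w_i)$ holds for $\Sigma_i^\lambda$. Just after the last prescribed time both $w_i$ are positive, and so $w_i\ge\Phi(\log(r/\eps))$ at that moment for some small $\eps$. By \eqref{e:Phi} and \eqref{e:kappa} this inequality persists. By Lemmas \ref{l:osc} and \ref{l:apriori} the solution is global, and therefore admissible.

By Lemma \ref{l:cpt}, the zero set of $\mathcal F$ is a compact subset of $\Omega$. The homotopy invariance of the Brouwer degree gives a zero with $\lambda=1$.
\end{proof}

\section{A gradient inequality near the equator map}\label{s:lower}

In this section we show that a latitude with a bounded number of sign changes moves away from zero. We use the variables $(\rho,\tau)$, we assume $t\ge2t_*$, and we write $w:=w_i$ and $w':=\de_\rho w$. Let
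$$d\mu:=\rho^2e^{\rho^2/4}d\rho,\qquad\LL:=\de_\rho^2+\Big(\frac2\rho+\frac\rho2\Big)\de_\rho,$$
and let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ be the norm and the scalar product of $L^2(\mu)$. We define
$$E(w):=\int\Big(\frac12w'^2-\frac{\sin^2w}{\rho^2}\Big)d\mu,\qquad X:=-\LL w-\frac{\sin2w}{\rho^2},\qquad f:=-\frac{h_iG'(w)}{\rho^2}.$$
Thus $E$ is the entropy relative to the equator map, $X$ is its gradient, and $\de_\tau w=-X+f$. All the integrations by parts below are justified by Lemma \ref{l:apriori}.

\subsection{Estimates for the coupling term}

We have
\begin{equation}\label{e:D}
\langle X,w\rangle=2E+\DD,\qquad\text{where}\quad\DD:=\int\frac{2\sin^2w-w\sin2w}{\rho^2}\,d\mu\ge c\int\frac{w^4}{\rho^2}\,d\mu .
\end{equation}
By H\"older's inequality and the bound $|w|\le Ce^{-\rho^2/4}$,
$$\|w\|^2\le\Big(\int w^4\rho^{-2}d\mu\Big)^{1/4}\Big(\int|w|^{4/3}\rho^{2/3}d\mu\Big)^{3/4}\le C\,\DD^{1/4}.$$
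Moreover $-E\le Ca+a^{-2}\|w\|^2$ for every $a\in(0,1)$. Hence
\begin{equation}\label{e:basic}
\|w\|\le C,\qquad\DD\ge c\|w\|^8,\qquad-E\le C\|w\|^{2/3}.
\end{equation}
Set $\bar\rho:=\min\{\rho,1\}$. Since $|w'|\le C/\bar\rho$, the function $|w|$ is at least $|w(\rho)|/2$ on an interval of length $c\bar\rho\,|w(\rho)|$ around $\rho$. Therefore
\begin{equation}\label{e:point}
(\bar\rho\,|w|)^3\le C\|w\|^2 .
\end{equation}
Since $|f|\le C\kappa\,\bar\rho^{14}|w|^{31}$, we get $\|f\|\le C\kappa\|w\|^9$. Our last condition on $\kappa$ is that, as a consequence,
\begin{equation}\label{e:f}
\|f\|\le\|w\|^9\qquad\text{and}\qquad\|f\|\,\|w\|\le\DD/8 .
\end{equation}

\subsection{The inequality}

\begin{lemma}[Gradient inequality with few sign changes]\label{l:grad}
For every $Z$ and $\Lambda_0\ge0$ there is $\delta>0$ such that, for every solution and at every time $t\ge2t_*$ at which $\ZZ(w)\le Z$ and $\|w\|\le\delta$,
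$$\|X-\Lambda w\|\ge\delta\|w\|\qquad\text{for every }\Lambda\in[0,\Lambda_0].$$
\end{lemma}

\begin{proof}
Otherwise there are $w_k$ and $\Lambda_k\to\Lambda$ such that $\|w_k\|\to0$ and the functions $y_k:=w_k/\|w_k\|$ satisfy
\begin{equation}\label{e:yk}
\LL y_k+(c_k\rho^{-2}+\Lambda_k)y_k\to0\quad\text{in }L^2(\mu),\qquad c_k:=\frac{\sin2w_k}{w_k}\in[0,2].
\end{equation}
By \eqref{e:point}, $c_k\to2$ locally uniformly in $(0,\infty)$. A subsequence of $y_k$ converges in $C^1_{loc}(0,\infty)$ to a solution of $\LL y+(2\rho^{-2}+\Lambda)y=0$ with at most $Z$ sign changes. Since $2>1/4$, every non-trivial solution of this equation changes sign infinitely often near $0$. Hence $y=0$. It remains to show that the norm of $y_k$ cannot concentrate at infinity or at the origin.

Let $\zeta$ be a cut-off function, equal to $0$ on $(0,1)$ and to $1$ on $(2,\infty)$. Testing \eqref{e:yk} with $\zeta^2y_k$, we get $\|(\zeta y_k)'\|\le C$. An integration by parts gives $\|\rho\,\zeta y_k\|\le4\|(\zeta y_k)'\|$, and so $\int_R^\infty y_k^2\,d\mu\le CR^{-2}$ for $R\ge2$.

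Near the origin we consider $\mathcal H:=\frac12(\rho w_k')^2+\sin^2w_k$. By the definition of $X$,
$$\rho\,\mathcal H'=-\Big(1+\frac{\rho^2}2\Big)(\rho w_k')^2-\rho^3X_kw_k'\ge-(2+\rho^2)\mathcal H-\rho^2|X_k|\sqrt{2\mathcal H}.$$
It follows that $\big(\rho\,e^{\rho^2/4}\sqrt{\mathcal H}\big)'\ge-\rho^2e^{\rho^2/4}|X_k|$. Integrating from $\rho$ to $1$, we find
$$\rho\,|w_k(\rho)|\le C\big(\sqrt{\mathcal H(1)}+\|X_k\|\big)\le C\|w_k\| .$$
Thus $\int_0^ay_k^2\,d\mu\le Ca$ for $a\le1$. Altogether $\|y_k\|\to0$, a contradiction.
\end{proof}

\subsection{Lower bounds}

\begin{prop}[Non-degeneracy]\label{p:lower}
There are positive constants $d_0\ge d_1\ge d_2\ge\cdots$ with the following properties.
\begin{itemize}
\item[(i)] Let $0<d\le d_Z$. Suppose that a global solution satisfies $\ZZ(w)\le Z$ and $E(w)\le-d$ at a time $\tau_1\ge\log(2t_*)$. Then $E(w)\le-d$ for $\tau\ge\tau_1$, and $E(w)\le-d_Z$ for $\tau\ge\tau_1+L(Z,d)$, where $L(Z,d)$ depends only on $Z$ and $d$.
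\item[(ii)] For every $K$ there is $L_K\ge1$ such that every admissible solution of order $K$ satisfies $E(w_1),E(w_2)\le-d_{2K}$ for $\tau\ge\log t_*+L_K$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $\delta$ be given by Lemma \ref{l:grad} with $\Lambda_0=0$, and let $\delta_1\in(0,\delta]$ satisfy $\delta_1^8\le\delta/2$. By \eqref{e:basic}, we can choose $d_Z$, non-increasing in $Z$, so that $\DD\ge4d_Z$ whenever $\|w\|\ge\delta_1$. Suppose that $-d_Z\le E\le-d$. There are two cases.
\begin{itemize}
\item If $\|w\|\le\delta_1$, then $\|X\|\ge\delta\|w\|\ge2\|f\|$ by Lemma \ref{l:grad} and \eqref{e:f}.
\item If $\|w\|\ge\delta_1$, then $\|X\|\|w\|\ge\DD/2\ge2\|f\|\|w\|$ by \eqref{e:D} and \eqref{e:f}.
\end{itemize}
Since $\|w\|\ge cd^{3/2}$ by \eqref{e:basic}, in both cases
$$\frac{dE}{d\tau}=-\|X\|^2+\langle X,f\rangle\le-\frac12\|X\|^2\le-c(Z,d)<0,$$
and (i) follows.

(ii) We claim that, for every global solution, $E(w)<0$ at some time $\tau\ge\log(2t_*)$. Suppose instead that $E\ge0$ at all these times. Then, by \eqref{e:D}, \eqref{e:basic} and \eqref{e:f},
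$$\frac12\frac d{d\tau}\|w\|^2=-2E-\DD+\langle f,w\rangle\le-\frac\DD2\le-c\|w\|^8 .$$
Thus $\|w\|\to0$ and $\int^\infty\DD\,d\tau<\infty$. As in the classical argument of \cite{BaTa}, we consider the quotient $\Lambda:=2E/\|w\|^2\ge0$. Since $\langle X-\Lambda w,w\rangle=\DD\ge0$, we have
$$\frac{d\Lambda}{d\tau}=\frac{2\langle X-\Lambda w,-X+f\rangle}{\|w\|^2}\le\frac{\|f\|^2-\|X-\Lambda w\|^2}{\|w\|^2}\le C\DD-\frac{\|X-\Lambda w\|^2}{\|w\|^2}.$$
In particular $\Lambda$ is bounded. Since $\ZZ(w)\le\deg P_i$, Lemma \ref{l:grad} gives $\frac{d\Lambda}{d\tau}\le C\DD-\delta^2$ for large $\tau$. This contradicts $\Lambda\ge0$ and proves the claim.

By scaling we can take $t_*=1$. At each fixed time, $E(w_i)$ depends continuously on the polynomials, by Lemma \ref{l:apriori} and dominated convergence. The claim and Lemma \ref{l:cpt} then give an $n=n(K)$ such that, for every admissible solution of order $K$, each $w_i$ satisfies $E(w_i)\le-1/n$ at some $\tau\in[\log2,n]$. We conclude by (i).
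\end{proof}

\section{Non-uniqueness of the tangent flow}\label{s:proof}

\subsection{The drift of the first component}

In the variables $(\rho,\tau)$, the system \eqref{e:w}--\eqref{e:v} is the gradient flow of the relative entropy (cp. \cite{De})
$$\mathcal E:=E(w_1)+E(w_2)+\int\Big(\frac12|Y'|^2-\frac{|v|^2}{\rho^2}+\sum_i\frac{h_iG(w_i)}{\rho^2}\Big)d\mu .$$
By Lemma \ref{l:apriori}, for $t\ge2t_*$ we have
\begin{equation}\label{e:entropy}
|\mathcal E|\le C\qquad\text{and}\qquad\frac{d\mathcal E}{d\tau}=-\|\de_\tau Y\|^2-\|\de_\tau w_1\|^2-\|\de_\tau w_2\|^2 .
\end{equation}

\begin{lemma}[Drift]\label{l:drift}
Let $d,\eps>0$. For every sufficiently large $\ell$ the following holds. Let $\{i,i'\}=\{1,2\}$, and let $I\subset[\log(2t_*),\infty)$ be an interval of length $\ell$. Suppose that a global solution satisfies $E(w_i)\le-d$ for $\tau\in I$, and that the zeros of $w_{i'}$ are $1/\ell$-dense in the rectangle $\{(\rho,\tau)\in[1/\ell,\ell]\times I\}$. Then $\alpha_i(0,\tau)\le\eps$ for some $\tau\in I$.
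\end{lemma}

\begin{proof}
By symmetry we can take $i=1$. Suppose that there are counterexamples with $\ell\to\infty$. By \eqref{e:entropy}, each $I$ contains a unit interval on which $\mathcal E$ decreases by at most $C/\ell$. We translate this interval to $[0,1]$ and pass to the limit by Lemma \ref{l:apriori}. The limit does not depend on $\tau$, and it satisfies $w_2\equiv0$, $E(w_1)\le-d$ and $\alpha_1(0)\ge\eps$. In particular $m_2\equiv0$. Writing $q$ and $m_1$ in the variable $\rho$, we get from \eqref{e:alpha}
$$\LL\alpha_1+q\alpha_1=m_1\alpha_1,\qquad\LL\alpha_2+q\alpha_2=-\cos(2\theta_0)\,m_1\alpha_1 .$$
We multiply the first equation by $\alpha_2$ and the second by $\alpha_1$, subtract, and integrate. The functions $\alpha_i$ are Lipschitz and have Gaussian decay, so there are no boundary terms, and
$$\int m_1\alpha_1\big(\alpha_2+\cos(2\theta_0)\,\alpha_1\big)\,d\mu=0 .$$
All the factors are non-negative, and thus $m_1\alpha_1\equiv0$. Now $w_1$ is analytic and not identically zero, while $\xi\to1$ and $w_1\to0$ at infinity. Hence $m_1>0$ on some interval. By analyticity $\alpha_1\equiv0$, which contradicts $\alpha_1(0)\ge\eps$.
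\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

We fix any $\kappa>0$ for which \eqref{e:kappa} and \eqref{e:f} hold.

\emph{Step 1. Choice of the multiple zeros.} For $j\ge1$, let $i(j):=1$ if $j$ is odd and $i(j):=2$ if $j$ is even, and let $i'(j)$ be the other index. We set $Z_0:=0$ and proceed by induction. Given $Z_{j-1}$, let $\ell_j\ge j$ be as in Lemma \ref{l:drift} with $d=d_{Z_{j-1}}$ and $\eps=1/j$. Let $k_j$ be the cardinality of a finite $1/(2\ell_j)$-dense subset of $[1/\ell_j,\ell_j]\times[0,\ell_j]$, and set $Z_j:=Z_{j-1}+2k_j$.

Once these numbers are fixed, we choose closed intervals $I_j$ of length $\ell_j$ on the $\tau$-axis, with $I_{j+1}$ to the left of $I_j$ and at distance
$$1+\max\big\{L(Z_j,d_{Z_{j+1}}),\,L(Z_{j-1},d_{Z_{j+1}})\big\}$$
from it. In the rectangle $[1/\ell_j,\ell_j]\times I_j$ we choose a $1/\ell_j$-dense set $S_j$ of $k_j$ points. After a small perturbation, all the points of $\bigcup_jS_j$ have distinct coordinates $r$ and distinct coordinates $t$.

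\emph{Step 2. Approximating solutions.} Given $n$, let $\Sigma_i$ be the union of the sets $S_j$ with $j\le n$ and $i'(j)=i$. We choose $t_*$ so small that $r\ge\sqrt{t_*}$ on $\Sigma_1\cup\Sigma_2$ and $\log t_*+L_{Z_n/2}\le\min I_n$. Let $u^n$ be the solution given by Proposition \ref{p:degree}. It is admissible of order $Z_n/2$. By Proposition \ref{p:lower}(ii), both its latitudes have entropy at most $-d_{Z_n}$ for $\tau\ge\min I_n$.

For $j<n$ and $\tau>\max I_{j+1}$, both latitudes have at most $Z_j$ sign changes, and $w^n_{i(j)}$ has at most $Z_{j-1}$. By Proposition \ref{p:lower}(i), the choice of the distances and downward induction on $j$, we get, for $j<n$ and $\tau\ge\min I_j$,
\begin{equation}\label{e:final}
E(w^n_1),\,E(w^n_2)\le-d_{Z_j}\qquad\text{and}\qquad E(w^n_{i(j)})\le-d_{Z_{j-1}} .
\end{equation}
Since $w^n_{i'(j)}$ vanishes on $S_j$, Lemma \ref{l:drift} gives
\begin{equation}\label{e:osc}
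\min_{\tau\in I_j}\alpha^n_{i(j)}(0,\tau)\le1/j\qquad\text{for every }j<n .
\end{equation}

\emph{Step 3. Passage to the limit.} As $n\to\infty$, a subsequence of $u^n$ converges smoothly on compact subsets of $\{r>0,\ t>0\}$ to a map $u$, and $U^n\to U$ locally uniformly in $\R^3\times(0,\infty)$. Let $J\Subset(0,\infty)$. On $J$ the numbers $\ZZ(w_i^n)$ are bounded. The multiple zeros with $t\in J$ belong to a fixed finite set, so they stay away from the origin. By \eqref{e:final} and dominated convergence, $w_i(\cdot,t)\not\equiv0$ for every $t$. Thus Proposition \ref{p:noblow} applies, and $u$ is a smooth solution of the flow on $\R^3\times(0,\infty)$.

The estimates of Lemma \ref{l:apriori} hold for $u$ and for all $t>0$. They give (i). They also show that $u-u_0$ and all its derivatives tend to zero as $t\to0$, locally uniformly in $\{x\neq0\}$. So $u$ is smooth up to $t=0$ away from the origin, and $u(\cdot,0)=u_0$.

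\emph{Step 4. The tangent flows.} The estimates of Lemma \ref{l:apriori} are invariant under $u\mapsto u_\lambda$, which gives the compactness in (ii) and shows that the limits have initial datum $u_0$. The rescalings are translations in $\tau$, and by \eqref{e:entropy} the total dissipation of $u$ is finite. Hence every limit is independent of $\tau$, that is, it is an expander. This proves (ii).

Finally we write $U(0,t)=(0,\cos\theta(t),\sin\theta(t))$, where $\theta$ is continuous and takes values in $[-\theta_0,\theta_0]$. Then
$$\alpha_1(0,t)=\sin(\theta_0+\theta(t))\qquad\text{and}\qquad\alpha_2(0,t)=\sin(\theta_0-\theta(t)).$$
Passing to the limit in \eqref{e:osc}, we obtain
$$\liminf_{t\to0}\theta(t)=-\theta_0\qquad\text{and}\qquad\limsup_{t\to0}\theta(t)=\theta_0 .$$
Thus every $\theta\in[-\theta_0,\theta_0]$ is the limit of $\theta(\lambda_k^2)$ for some sequence $\lambda_k\to0$. By Lemma \ref{l:apriori}(ii), along a subsequence the first components of $u_{\lambda_k}$ converge locally uniformly up to $x=0$. The corresponding tangent flow takes the value $(0,\cos\theta,\sin\theta)$ there, which proves (iii). Notice that, if $\log\lambda_k^2$ is taken in the intervals $I_j$ as in \eqref{e:osc}, one of the two latitudes tends to zero, so these tangent flows are singular along $\{x=0\}$. \qed

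\end{document}
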